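\documentclass{elsarticle}

\usepackage{amsfonts,amsmath,amssymb}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\ee}{\mathrm{e}}

\begin{document}

\begin{frontmatter}

\title{On the nonequilibrium stationary state of a semilinear
wave equation between two heat baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heat conduction can be modeled by a Hamiltonian system whose ends are in
contact with heat baths at different temperatures. The first question
about such a model is whether it settles to a unique stationary state.
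The answer is known for a class of finite chains of oscillators. For
nonlinear Hamiltonian fields, to our knowledge, even the existence of a
stationary state has been open. In this paper we answer the question for
the wave equation $u_{tt}-u_{xx}+F'(u)=0$ on an interval with Langevin
baths at the two ends. Here $F$ is any confining polynomial of degree at
least four, so the $\phi^4$ model with one or two wells is included.
For all lengths, temperatures and friction coefficients we prove that
there is exactly one stationary state and that it attracts every initial
state exponentially fast. No frequency cutoff is used. The proof rests on
sidewise estimates, which yield an observability inequality at high
energy and an observer that is steered through the baths.
\end{abstract}

\begin{keyword}
Nonequilibrium stationary state \sep heat bath \sep
observability inequality \sep nodal observer \sep
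exponential mixing \sep semilinear wave equation
\MSC[2020] 82C05 \sep 60H15 \sep 35L71 \sep 37A25 \sep 93B07
\end{keyword}

\end{frontmatter}

\section*{Introduction}

We study a nonlinear string that connects two heat baths. Inside the
string the motion is deterministic and conserves energy. Friction and
thermal noise act only at the two end points. If the temperatures differ,
there is no formula for a stationary state, and it is not clear a priori
that the baths can remove the energy which they supply. Existence,
uniqueness and attractivity of the stationary state are the first steps
in the mathematical theory of heat conduction, see \cite{BLR}.

For finite anharmonic chains these steps were carried out by Eckmann,
Pillet and Rey-Bellet \cite{EPR}, Eckmann and Hairer \cite{EH} and
Rey-Bellet and Thomas \cite{RT02}. For networks of oscillators see
\cite{CEHR}. These results require that the coupling potential grows at
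least as fast as the pinning potential. A discretized semilinear wave
equation violates this condition. Hairer and Mattingly \cite{HM} showed
that for such chains breathers can trap the energy and destroy the
spectral gap.

The corresponding problem for a field was taken up by Rey-Bellet and
Thomas \cite{RT05}, which is the work closest to ours. They coupled the
cubic wave equation in one space dimension to two reservoirs. They proved
global existence below the energy space and, for equal temperatures, the
invariance of the Gibbs measure. Stationary energy flow in a linear field
is studied in \cite{Th}. Ergodicity of nonlinear wave equations is known
if the damping acts in the whole domain \cite{Ma,To}, and for localized
damping with a bounded noise of finite energy \cite{LWXZZ}. We know of no
construction of a stationary state for a nonlinear Hamiltonian field
between two baths at different temperatures. Two difficulties meet in
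this problem. Thermal noise excites all frequencies, so the energy of the
solutions is infinite. Moreover, neither noise nor friction is present
where the nonlinearity acts.

We solve the problem for Langevin baths at the ends of an interval. Our
main result, Theorem \ref{main}, states that there is a unique stationary
state and that it attracts all initial states at an exponential rate.
There is no smallness assumption and no bound on the degree of the
potential. Thus the slow relaxation found in \cite{HM} is absent in the
continuum. The convergence holds in a Wasserstein distance. It holds in
total variation if and only if one of the baths does not reflect waves.
Our baths are the continuum version of those in \cite{HM,CEHR}. They
differ from the finite rank reservoirs of \cite{RT05}, which we do not
treat.

The method comes from the work of Gugat, Giesselmann and Kunkel
\cite{GGK} on observers for gas networks. They consider node conditions
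of the form $R_{out}=\mu R_{in}+\mbox{input}$ with $|\mu|<1$. They
integrate the energy density in time and propagate this quantity in
space, starting from a node. This sidewise estimate bounds the energy by
the nodal dissipation and gives exponential synchronization. A Langevin
bath is a node condition of exactly this form, with white noise as input.
We use sidewise propagation twice. First it gives a Lyapunov function.
Here the observability constant must not depend on the size of the
solution, in contrast to \cite{GGK}, and we have to show that the rough
part of the field does almost no work. Then it gives the synchronization
of two solutions. Since our nonlinearity is not dissipative, the observer
has to be steered, and we hide the steering in the thermal noise.

Several further ideas are borrowed. The multipliers that make the
observability constant uniform go back to Zuazua \cite{Zu}. The splitting
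into high and low frequencies is in the spirit of Bourgain \cite{Bo}, and
an integration by parts in time against a rough linear wave appears in
\cite{OP}. Control by a sidewise Cauchy problem is described in
\cite{Li}. The use of time reversal to connect steady states is due to
Joly and Laurent \cite{JL}. Couplings are built from controls in
\cite{Sh}, and the last step follows the weak Harris theorem of Hairer,
Mattingly and Scheutzow \cite{HMS}.

The paper is organized in the following way. Section \ref{sec:model}
contains the model and Section \ref{sec:local} a local existence result.
In Section \ref{sec:rough} we estimate the work done by the rough part of
the state. The observability inequality and the Lyapunov function are
derived in Section \ref{sec:obs}. In Section \ref{sec:observer} we
construct the observer. The main theorem is stated and proved in Section
\ref{sec:main}.

\section{A semilinear string between two heat baths}
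\label{sec:model}

\subsection{The wave equation and the bath conditions}

Let a length $L>0$, friction coefficients $\gamma_0,\gamma_1>0$ and
temperatures $\Theta_0,\Theta_1>0$ be given. Define
$\kappa_j=\sqrt{2\gamma_j\Theta_j}$. Let $F$ be a real polynomial of even
degree $p+1\geq4$ with positive leading coefficient, and let $f=F'$.
After adding a constant, we may assume that $F(s)$ is bounded above and
below by positive multiples of $1+|s|^{p+1}$. We consider the system
\[
{\bf (S)}\quad
\left\{
\begin{array}{l}
u_{tt}-u_{xx}+f(u)=0,\qquad t>0,\ x\in(0,L),\\[1mm]
u_x(t,0)=\gamma_0\,u_t(t,0)-\kappa_0\,\dot\omega_0(t),\\[1mm]
u_x(t,L)=-\gamma_1\,u_t(t,L)+\kappa_1\,\dot\omega_1(t).
\end{array}
\right.
\]
We call $\omega=(\omega_0,\omega_1)$ the input. The heat baths correspond
to $\omega=W$, a standard Brownian motion in $\R^2$. The energy of a
state $U=(u,u_t)$ in $\cE=H^1(0,L)\times L^2(0,L)$ is
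\[
E(U)=\int_0^L\tfrac12u_t^2+\tfrac12u_x^2+F(u)\,dx .
\]
Throughout the paper we fix
\begin{equation}\label{alpha}
T=16L,\qquad \frac12-\frac1{8p}\leq\alpha<\frac12 .
\end{equation}
Unless stated otherwise, $C$ and $c$ denote positive constants that
depend only on $L$, $F$, $\gamma_j$, $\Theta_j$ and $\alpha$. They may
change from line to line.

\subsection{Riemann invariants and the state space}

The Riemann invariants $R_\pm=u_t\mp u_x$ satisfy
$(\partial_t\pm\partial_x)R_\pm=-f(u)$. The bath conditions become
\begin{equation}\label{node}
R_+(t,0)=\mu_0R_-(t,0)+\sigma_0\dot\omega_0,\qquad
R_-(t,L)=\mu_1R_+(t,L)+\sigma_1\dot\omega_1,
\end{equation}
where
\[
\mu_j=\frac{1-\gamma_j}{1+\gamma_j}\in(-1,1),\qquad
\sigma_j=\frac{2\kappa_j}{1+\gamma_j}=\sqrt{2\Theta_j(1-\mu_j^2)} .
\]
For a state $U$, let $\rho_\pm$ be the primitives of $R_\pm$ with respect
to $x$ that vanish at $x=0$. With the H\"older seminorm $[\,\cdot\,]_\alpha$
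define
\[
\ell(U)=\frac{\int_0^Lu_t\,dx+\gamma_0u(0)+\gamma_1u(L)}{\gamma_0+\gamma_1},
\qquad
\|U\|=|\ell(U)|+[\rho_+]_\alpha+[\rho_-]_\alpha .
\]
The state space $X$ is the completion of the smooth states in this norm.
It is a separable Banach space. For $U\in X$ the function $u$ is H\"older
continuous and $u_t$ is the derivative of a H\"older continuous function.
The embedding $\cE\subset X$ is compact. We identify a number $a$ with
the constant state $(a,0)$. Then $\Pi U=U-\ell(U)$ is a projection of
norm one onto $X_0=\ker\ell$.

Let $H$ be the space of $h\in H^1((0,T);\R^2)$ with $h(0)=0$, with the
norm $\|h\|_H=\|\dot h\|_{L^2}$. Let $\cW$ be its completion in the norm
$\|\omega\|=[\omega]_\alpha$. The law of $W$ on $[0,T]$ is a Gaussian
measure on $\cW$ with full support and Cameron--Martin space $H$.

\section{A local existence result}
\label{sec:local}

For $f=0$, system {\bf (S)} is solved by following the characteristics.
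On $Q=[0,T]\times[0,L]$ the solution for $(U,\omega)\in X\times\cW$ is
\begin{equation}\label{linear}
z(t,x)=z_+(t-x)+z_-(t+x),\qquad
\|z_\pm\|_{C^\alpha}\leq C(\|U\|+\|\omega\|),
\end{equation}
since $z_\pm$ are pieced together from finitely many translates and
reflections of $\rho_\pm$ and $\omega_j$. We extend $z_\pm$ to compactly
supported functions on $\R$ with the same bound. Up to time $t$, the
value of $\ell$ changes by
$(\kappa_0\omega_0(t)+\kappa_1\omega_1(t))/(\gamma_0+\gamma_1)$.
For $\omega=0$ the Riemann invariants are multiplied by $\mu_0\mu_1$
after the time $2L$. So for $\omega=0$ the state at time $T$ is
\begin{equation}\label{ST}
S\,U=\ell(U)+\varrho\,\Pi U,\qquad \varrho=(\mu_0\mu_1)^8\in[0,1).
\end{equation}

For a bounded function $\varphi$, let $\mathcal D\varphi$ be the solution
of $u_{tt}-u_{xx}=\varphi$ with \eqref{node}, zero input and zero initial
state. Since $|\mu_j|<1$, integration along the characteristics gives
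\begin{equation}\label{duhamel}
\|R_\pm(t)\|_\infty\leq\int_0^t\|\varphi(s)\|_\infty ds,\qquad
\|\mathcal D\varphi(t)\|_\infty\leq\int_0^t(t-s)\|\varphi(s)\|_\infty ds .
\end{equation}
A solution of {\bf (S)} is a continuous function $u$ with
$u=z-\mathcal Df(u)$. If $U\in\cE$ and $\omega\in H$, then $R_\pm$ have
traces in $L^2$ on all horizontal and vertical segments, and we speak of
a finite energy solution. For $R\geq1$ we write $K(R)$ for any quantity
of the form $\exp(CR^{(p-1)/2})$.

\begin{theorem}\label{local}
For $(U,\omega)\in X\times\cW$, system {\bf (S)} has a unique maximal
solution. If $u$ is bounded, it exists on $[0,T]$. Two solutions that are
bounded by $R$ on $Q$ satisfy
\begin{equation}\label{lipschitz}
\sup_{t\leq T}\|U(t)-\tilde U(t)\|\leq
K(R)\big(\|U-\tilde U\|+\|\omega-\tilde\omega\|\big).
\end{equation}
\end{theorem}

\textbf{Proof:}
By \eqref{duhamel}, the map $u\mapsto z-\mathcal Df(u)$ is a contraction
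in the maximum norm on short time intervals. This gives the first two
assertions. On $[-R,R]$ we have $|f'|\leq CR^{p-1}$. Moreover,
\begin{equation}\label{gronwall}
m(t)\leq m_0+A\int_0^t(t-s)\,m(s)\,ds
\quad\mbox{implies}\quad m(t)\leq m_0\cosh(\sqrt A\,t).
\end{equation}
This bounds $\|u-\tilde u\|_\infty$. Then \eqref{linear} and
\eqref{duhamel} yield \eqref{lipschitz}. $\Box$

\section{The work done by the rough part of the state}
\label{sec:rough}

In this section and in Theorem \ref{observability} the setting is as
follows. Let $D$ be a large number and $\sE=D^{p+1}$. We assume that the
initial state and the input are split as $U=\xi+\zeta$ and
$\omega=h+\omega'$, where
\begin{equation}\label{split}
E(\xi)+\|h\|_H^2\leq\sE,\qquad \|\zeta\|\leq D^{1/8},\qquad
\|\omega'\|\leq D^{1/8}.
\end{equation}
Let $z$ be the linear solution \eqref{linear} for $(\zeta,\omega')$. Then
$v=u-z$ has finite energy.

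Let $J_M$ be the convolution in $t$ with $M\phi(Mt)$. Here $\phi$ is a
real even Schwartz function whose Fourier transform equals one on
$[-1,1]$ and vanishes outside $[-2,2]$. With $N=D^p$ define
\[
z^\flat=J_Nz,\qquad
z^\sharp=z-z^\flat=\sum_{M=N,2N,4N,\dots}z_M,\qquad z_M=(J_{2M}-J_M)z .
\]
We write $\partial$ for $\partial_t$ or $\partial_x$. By \eqref{linear},
\begin{equation}\label{zM}
\|z_M\|_\infty+M^{-1}\|\partial z_M\|_\infty\leq CD^{1/8}M^{-\alpha}.
\end{equation}
Due to \eqref{alpha} we have $D^{1/8}N^{-\alpha}\leq\delta:=D^{1/4-p/2}$.
Note that $\delta\leq1/D$. Thus
\begin{equation}\label{zflat}
\|z^\sharp\|_\infty\leq C\delta,\qquad \|z^\flat\|_\infty\leq CD^{1/8},\qquad
\|\partial z^\flat\|_\infty\leq CN\delta=C\sqrt\sE\,D^{-1/4}.
\end{equation}
The function $y=u-z^\sharp=v+z^\flat$ has finite energy and satisfies
\begin{equation}\label{yeq}
y_{tt}-y_{xx}+f(y)=-r,\qquad r=f(y+z^\sharp)-f(y).
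\end{equation}
Its Riemann invariants $Y_\pm$ satisfy \eqref{node} with functions $k_j$
in place of $\sigma_j\dot\omega_j$, where
$\|k_j\|_{L^2}^2\leq C\|h\|_H^2+C\sE D^{-1/2}$. We write $E_y(t)$ for the
energy of $y$ and define the nodal observation
\[
\cO(t)=\int_0^t(y_t^2+y_x^2)(s,0)+(y_t^2+y_x^2)(s,L)\,ds .
\]
The derivative of $|y|^{(p+3)/2}$ is bounded by $C|y|^{(p+1)/2}|y_x|$.
Hence
\begin{equation}\label{sup}
\|y(t)\|_\infty^{(p+3)/2}\leq CE_y(t).
\end{equation}

We call $\tau:[0,L]\to[0,t_*]$ admissible if it has Lipschitz constant at
most one. We define $\Omega_\tau=\{(t,x):0\leq t\leq\tau(x)\}$.

\begin{lemma}\label{work}
Let $B\geq1$. Assume that $u$ exists on $[0,t_*]$, $t_*\leq T$, and that
\begin{equation}\label{boot}
E_y(t)\leq B\sE,\qquad \cO(t_*)\leq B\sE,\qquad
\int_0^LF(y(\tau(x),x))\,dx\leq B\sE
\end{equation}
for all $t\leq t_*$ and all admissible $\tau$. Then there is a constant
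$C_B$ such that, for $D$ sufficiently large and all admissible $\tau$,
\begin{equation}\label{work1}
\Big|\iint_{\Omega_\tau}r\,y_t\Big|\leq C_B\,\frac{\sE}{D}.
\end{equation}
If $t_*=T$, we also have
\begin{equation}\label{work2}
\Big|\iint_Q(L-x)\,r\,y_x\Big|+\iint_Q|r\,y|\leq
\frac{C_B}D\Big(\sE+\int_0^TF(y(t,0))\,dt\Big).
\end{equation}
\end{lemma}

\textbf{Proof:}
In this proof $C$ may depend on $B$. Let $\Omega=\Omega_\tau$ and
$g=1_\Omega f(y)$. Let $\beta(M)$ be the distance in $L^1(\R\times(0,L))$
from $g$ to the functions whose spectrum in $t$ lies in $[-M,M]$. Then
$\|(1-J_M)g\|_{L^1}\leq C\beta(M)$. The main point is the bound
\begin{equation}\label{beta}
\beta(M)\leq CD^{p-1}\sqrt\sE/M\qquad\mbox{for }M\geq N.
\end{equation}

{\bf Step 1 (Bounds along the characteristics).}
Each characteristic segment $\Sigma\subset\Omega$ is part of the graph of
an admissible function. So \eqref{boot} and H\"older's inequality give
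\begin{equation}\label{char}
\int_\Sigma(|y|+D)^m\,dx\leq CD^m\qquad\mbox{for }0\leq m\leq p+1.
\end{equation}
The same bound holds on the graphs of $0$ and of $\tau$. In particular,
$\beta(M)\leq CD^p$ and
$\|1_\Omega r\|_{L^1}\leq C\delta D^{p-1}\leq C\sqrt\sE$.

A backward characteristic that starts in $\Omega$ stays in $\Omega$ until
it meets the initial line or an end of the string. Hence in $\Omega$ we
have
\begin{equation}\label{Y}
\begin{split}
Y_+(t,x)&=b_+(t-x)-\int_0^x(g+1_\Omega r)(t-x+s,s)\,ds,\\
Y_-(t,x)&=b_-(t+x)-\int_x^L(g+1_\Omega r)(t+x-s,s)\,ds .
\end{split}
\end{equation}
Here $b_\pm$ consist of the initial values and the incoming boundary
values, extended by zero. By \eqref{boot} their norms in $L^1$ and $L^2$
are at most $C\sqrt\sE$. In Steps 1 and 2 we use \eqref{Y} as the
definition of $Y_\pm$ for all $t\in\R$, and we extend $y$ from $\Omega$
to $\R\times[0,L]$ by $y_t=(Y_++Y_-)/2$. The integrals in \eqref{Y} are
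bounded by $CD^p$. Thus for $M\geq D^{p-1}$ and all $s,t\in\R$,
\[
|y(t,x)-y(s,x)|\leq C\sqrt{\sE|t-s|}+CD^p|t-s|\leq CD(1+M|t-s|).
\]
For $\bar y=J_{2M}y$ this yields
\begin{equation}\label{ybar}
|\bar y(t,x)-y(s,x)|\leq CD(1+M|t-s|).
\end{equation}

{\bf Step 2 (A recursion for $\beta$).}
By \eqref{Y} we have $|(1-J_M)Y_\pm(t,x)|\leq a_\pm(t\mp x)$ with
functions $a_\pm$ that satisfy
$\|a_\pm\|_{L^1(\R)}\leq C(\sqrt\sE+\beta(M))$. Moreover,
$y-\bar y=(1-J_{2M})(1-J_M)y$. The operator $1-J_{2M}$ is $\partial_t$
followed by the convolution with a kernel of $L^1$-norm at most $C/M$.
Therefore
\[
|y-\bar y|\leq\tilde a_+(t-x)+\tilde a_-(t+x),\qquad
\|\tilde a_\pm\|_{L^1(\R)}\leq C(\sqrt\sE+\beta(M))/M .
\]
By \eqref{ybar}, $|f(y)-f(\bar y)|\leq C(|y|+D)^{p-1}|y-\bar y|$. We
integrate each of the two resulting terms first along the characteristics
on which $\tilde a_\pm$ is constant. With \eqref{char} we obtain
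\begin{equation}\label{approx1}
\|g-1_\Omega f(\bar y)\|_{L^1}\leq CD^{p-1}(\sqrt\sE+\beta(M))/M .
\end{equation}
Next, we have
$|1_\Omega-J_M1_\Omega|(t,x)\leq C\sum_{s\in\{0,\tau(x)\}}(1+M|t-s|)^{-p-2}$.
For both values of $s$, \eqref{ybar} gives
$|f(\bar y(t,x))|\leq C(|y(s,x)|+D)^p(1+M|t-s|)^p$. Hence
\begin{equation}\label{approx2}
\|(1_\Omega-J_M1_\Omega)f(\bar y)\|_{L^1}\leq CD^p/M\leq CD^{p-1}\sqrt\sE/M.
\end{equation}
Since $f$ is a polynomial of degree $p$, the spectrum of
$(J_M1_\Omega)f(\bar y)$ lies in $[-5pM,5pM]$. So \eqref{approx1} and
\eqref{approx2} imply
\[
\beta(5pM)\leq C\,\frac{D^{p-1}}M\big(\sqrt\sE+\beta(M)\big)
\qquad\mbox{for }M\geq D^{p-1}.
\]
For $M\geq D^p$ and $D\geq(5p)^{p+1}$ we can apply this $p+1$ times. The
result is
\[
\beta(M)\leq C\,\frac{D^{p-1}}M\sqrt\sE+C\Big(\frac{D^{p-1}}M\Big)^{p+1}D^p .
\]
Since $D^{p-1}/M\leq1/D$, this proves \eqref{beta}.

{\bf Step 3 (Conclusion).}
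The function $\partial z_M$ is orthogonal to all functions with spectrum
in $[-M,M]$. Thus \eqref{zM} and \eqref{beta} give
\begin{equation}\label{dual}
\sum_M\int_0^L\Big|\int_\R g\,\partial z_M\,dt\Big|\,dx
\leq C\delta D^{p-1}\sqrt\sE=C\sE D^{-5/4}.
\end{equation}
We have $|r-f'(y)z^\sharp|\leq C\delta^2(1+|y|)^{p-1}$. By \eqref{sup},
$|y|\leq CD^2$ in $\Omega$, so that
$(1+|y|)^{p-1}\leq CD^{p-3}\sqrt{F(y)}$. Hence
\[
\iint_\Omega|r-f'(y)z^\sharp|\,|\partial y|\leq C\delta^2D^{p-3}\sE=C\sE D^{-5/2}.
\]
It remains to consider $z^\sharp\,\partial f(y)$. Integration by parts
gives
\[
\iint_\Omega z_M\,\partial_tf(y)=
\int_0^L\big[z_Mf(y)\big]_{t=0}^{\tau(x)}dx-\iint g\,\partial_tz_M .
\]
The first terms on the right add up to at most $C\delta\sE$. With
\eqref{dual} we obtain \eqref{work1}. For $\Omega=Q$ we have
\begin{multline*}
\iint_Q(L-x)z_M\,\partial_xf(y)\\
=-L\int_0^T(z_Mf(y))(t,0)\,dt+\iint g\,z_M-\iint(L-x)\,g\,\partial_xz_M .
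\end{multline*}
We sum over $M$ and use $|f|\leq CF$, $|ry|\leq C\delta F(y)$ and
\eqref{dual}. This yields \eqref{work2}. $\Box$

\medskip
Now we remove the assumption \eqref{boot}. Define
$\Lambda=\|h\|_H^2+\sE D^{-1/2}$.

\begin{lemma}\label{energy}
There are constants $B$ and $D_0$ such that for $D\geq D_0$ the solution
exists on $[0,T]$ and satisfies \eqref{boot} with $t_*=T$. Moreover, for
$0\leq s\leq t\leq T$,
\begin{equation}\label{dissipation}
E_y(t)+c\,\big(\cO(t)-\cO(s)\big)\leq E_y(s)+C\Lambda .
\end{equation}
\end{lemma}

\textbf{Proof:}
We multiply \eqref{yeq} by $y_t$ and integrate over $\Omega_\tau$. For
$\|\tau'\|_\infty<1$ this gives
\begin{multline*}
\int_0^L\Big(\tfrac12y_t^2+\tfrac12y_x^2+\tau'y_ty_x+F(y)\Big)(\tau(x),x)\,dx
+\frac14\int_0^{\tau(0)}(Y_-^2-Y_+^2)(t,0)\,dt\\
+\frac14\int_0^{\tau(L)}(Y_+^2-Y_-^2)(t,L)\,dt
=E_y(0)-\iint_{\Omega_\tau}r\,y_t .
\end{multline*}
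The first integrand is at least $F(y)$. Since $|\mu_j|<1$, the integrands
at the two nodes are at least $c(Y_+^2+Y_-^2)-Ck_j^2$. By \eqref{split}
and \eqref{zflat} we have $E_y(0)\leq C\sE$.

Assume that \eqref{boot} holds up to $t_*$. By \eqref{work1}, the three
quantities in \eqref{boot} are then at most $C_0\sE+C_B\sE/D$, where
$C_0\geq1$ does not depend on $B$. For Lipschitz constant one this follows
by approximating $\tau$ with $(1-\varepsilon)\tau$. Choose $B=3C_0$ and
$D_0\geq C_B$. The suprema of the three quantities are continuous in
$t_*$, so \eqref{boot} holds as long as $u$ exists. By \eqref{sup}, $u$
is bounded, and by Theorem \ref{local} it exists on $[0,T]$. The
difference of the identities for $\tau\equiv t$ and $\tau\equiv s$ gives
\eqref{dissipation}. $\Box$

\section{An observability inequality at high energy}
\label{sec:obs}

We now bound the energy by the nodal observation. It is essential that
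the constants do not depend on $\sE$.

\begin{theorem}\label{observability}
Assume that \eqref{split} holds with $D$ sufficiently large. Then
\begin{equation}\label{obs}
\int_0^TE_y(t)\,dt\leq4L\big(E_y(0)+E_y(T)\big)+2L\,\cO(T)+C\sE D^{-1/2}.
\end{equation}
Moreover, there is a constant $\lambda_0<1$ such that
\begin{equation}\label{decay}
E_y(T)\leq\lambda_0E_y(0)+C\Lambda .
\end{equation}
\end{theorem}

\textbf{Proof:}
Consider the sidewise energy
\[
\cH(x)=\int_0^T\tfrac12y_t^2+\tfrac12y_x^2-F(y)\,dt .
\]
Due to the sign in front of $F$, the term $f(y)$ drops out of its
derivative. Indeed, \eqref{yeq} gives
$\cH'(x)=[y_ty_x]_{t=0}^T+\int_0^Tr\,y_x\,dt$. We insert this into
$\int_0^L\cH\,dx=L\cH(0)+\int_0^L(L-x)\cH'\,dx$. For large $D$, the
boundary integral in \eqref{work2} is absorbed by the term
$-L\int_0^TF(y(t,0))\,dt$ in $L\cH(0)$. Hence
\begin{equation}\label{side}
\iint_Q\tfrac12y_t^2+\tfrac12y_x^2-F(y)\leq
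L\big(E_y(0)+E_y(T)\big)+\frac L2\,\cO(T)+C\,\frac\sE D .
\end{equation}
Multiplication of \eqref{yeq} by $y$ gives
\begin{multline}\label{virial}
\iint_Qy_x^2-y_t^2+yf(y)\\
=\int_0^T[yy_x]_{x=0}^L\,dt-\int_0^L[yy_t]_{t=0}^T\,dx-\iint_Qry
\leq C\sE D^{-1/2}.
\end{multline}
Here we have used \eqref{boot}, $|ry|\leq C\delta F(y)$, and the bound
$|y|\leq C\sE^{1/3}$ from \eqref{sup}. Since $p+1\geq4$, we have
$\frac38sf(s)-F(s)\geq\frac14F(s)-C$. So \eqref{side} plus $3/8$ times
\eqref{virial} yields \eqref{obs}.

By \eqref{dissipation} we have $E_y(T)\leq E_y(t)+C\Lambda$ and
$c\,\cO(T)\leq E_y(0)-E_y(T)+C\Lambda$. With $T=16L$, \eqref{obs} implies
$(12+2/c)E_y(T)\leq(4+2/c)E_y(0)+C\Lambda$. This is \eqref{decay}. $\Box$

\medskip
Every pair $(U,\omega)$ satisfies \eqref{split} for large $D$. So all
solutions are global. We denote the state at time $T$ by
$\Phi(U,\omega)$. As a substitute for the energy we define, with
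$q=8(p+1)$,
\begin{align*}
\cV(U)&=\inf\big\{E(\xi)+\|\zeta\|^q:\ U=\xi+\zeta,\ \xi\in\cE,\ \zeta\in X_0\big\},\\
\cN(\omega)&=\inf\big\{\|h\|_H^2+\|\omega-h\|^q:\ h\in H\big\}.
\end{align*}
We have $\cV(U)\leq C(1+\|U\|)^q$, and the sublevel sets of $\cV$ are
bounded in $X$. The function $\cV$ is the infimum over $\eta\in\cE$ of
the continuous functions $E(\eta+\ell(U-\eta))+\|\Pi(U-\eta)\|^q$. It is
also lower semicontinuous, by weak compactness in $\cE$. Hence it is
continuous.

The function $\cN$ is continuous, convex and even. Borell's inequality
\cite{Bor} states the following. If $\Prob(\|W\|\leq R)\geq1/2$, then
with probability at least $1-\ee^{-s^2/2}$ there is $h\in H$ with
$\|h\|_H\leq s$ and $\|W-h\|\leq R$. Therefore
\begin{equation}\label{borell}
\Ex\,\ee^{\cN(W)/4}<\infty .
\end{equation}

\begin{theorem}\label{lyapunov}
There are $\lambda\in(0,1)$ and $C_1\geq1$ such that for all
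$(U,\omega)\in X\times\cW$
\begin{gather}
\cV(\Phi(U,\omega))\leq\lambda\cV(U)+C_1(1+\cN(\omega)),\label{lyap1}\\
\sup_Q|u|^{(p+3)/2}+\sup_{t\leq T}\cV(U(t))\leq C_1(1+\cV(U)+\cN(\omega)).
\label{lyap2}
\end{gather}
\end{theorem}

\textbf{Proof:}
Take any splittings $U=\xi+\zeta$ with $\zeta\in X_0$ and
$\omega=h+\omega'$. Then \eqref{split} holds with
\[
\sE=E(\xi)+\|\zeta\|^q+\|h\|_H^2+\|\omega'\|^q+\sE_0,
\]
where $\sE_0$ is a large constant. Let $Z=(z,z_t)$. We split $U(t)$ into
$\zeta(t)=\Pi Z(t)$ and $\xi(t)=(v,v_t)(t)+\ell(Z(t))$. We have
$|\ell(Z(t))|\leq CD^{1/8}$. So \eqref{zflat} and \eqref{boot} give
$|E(\xi(t))-E_y(t)|\leq C\sE D^{-1/4}$. With \eqref{linear} and
\eqref{sup} this implies \eqref{lyap2}. By \eqref{decay},
\[
E(\xi(T))\leq\lambda_0E(\xi)+C\|h\|_H^2+C\sE D^{-1/4}.
\]
By \eqref{ST}, $\|\zeta(T)\|\leq\varrho\|\zeta\|+C\|\omega'\|$. We may
assume that $\lambda_0>\varrho^q$. Then
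$\|\zeta(T)\|^q\leq\lambda_0\|\zeta\|^q+C\|\omega'\|^q$. Choose $\sE_0$
so large that $CD^{-1/4}\leq(1-\lambda_0)/2$. Taking the infimum over the
splittings, we obtain \eqref{lyap1} with $\lambda=(1+\lambda_0)/2$.
$\Box$

\medskip
By Theorems \ref{local} and \ref{lyapunov}, the state at time $t$ is a
Lipschitz function of the initial state and the input on bounded sets.
Thus for $\omega=W$ system {\bf (S)} defines a Markov process on $X$ with
the Feller property. We write $P_t(U,\cdot)$ for the law of $U(t)$, and
$P=P_T$.

\section{An observer that is steered through the nodes}
\label{sec:observer}

The observer is a second copy of {\bf (S)} with a different initial
state. It receives the input $\omega+h$. Rough waves in the initial error
cannot be cancelled by a correction $h\in H$, but they decay by
reflection. The next theorem shows that everything else can be cancelled
exactly.

\begin{theorem}\label{steering}
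Let $R\geq1$, $\xi\in\cE$ and $\zeta\in X$ be given with
$\varepsilon=\|\xi\|_{\cE}+\|\zeta\|\leq1/K(R)$. Then to each continuous
function $u$ with $|u|\leq R$ on $Q$ we can assign $h[u]\in H$ such that
\begin{equation}\label{hbounds}
\|h[u]\|_H\leq K(R)\,\varepsilon,\qquad
\|h[u]-h[\tilde u]\|_H\leq K(R)\,\varepsilon\,\|u-\tilde u\|_\infty ,
\end{equation}
and such that, whenever $u$ is the solution for $(U,\omega)$,
\begin{equation}\label{sync}
\Phi(U+\xi+\zeta,\ \omega+h[u])=\Phi(U,\omega)+S\zeta .
\end{equation}
\end{theorem}

\textbf{Proof:}
Let $z$ be the linear solution for $(\zeta,0)$. Let $\langle w\rangle$ be
the point of $[-1,1]$ closest to $w$. On $\R^2$ we consider the error
equation
\begin{equation}\label{diff}
w_{tt}-w_{xx}+1_Q\big(f(u+z+\langle w\rangle)-f(u)\big)=0 .
\end{equation}
The nonlinear term has the Lipschitz constant $CR^{p-1}$ with respect to
$w$, and for $w=0$ it is bounded by $CR^{p-1}\varepsilon$. For Cauchy
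data in $H^1\times L^2$ on a horizontal or a vertical segment,
d'Alembert's formula turns \eqref{diff} into a Volterra equation. So
there is a unique solution in the domain of determinacy, and
\eqref{gronwall} bounds its maximum. Integration along the
characteristics then bounds the traces of $w_t\pm w_x$ in $L^2$ on
horizontal and vertical segments. We solve three such problems.

Extend $\xi$ to a compactly supported pair on $\R$ of comparable norm.
Let $w^1$ have these data at $t=0$, and let $w^2$ have zero data at
$t=T$. Fix a smooth function $\chi(t)$ with $\chi=1$ for $t\leq2L$ and
$\chi=0$ for $t\geq T-2L$. Let $w$ solve the sidewise problem with the
data
\[
(w,w_x)=\chi\,(w^1,w^1_x)+(1-\chi)\,(w^2,w^2_x)
\quad\mbox{for }x=0,\ -2L\leq t\leq T+2L .
\]
The domain of determinacy contains $Q$. By uniqueness for the sidewise
problem, we have $w=w^1$ near the lower side of $Q$ and $w=w^2$ near the
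upper side. So the state of $w$ is $\xi$ at $t=0$ and zero at $t=T$. The
maxima and the traces of $w^1$, $w^2$ and $w$ are bounded by
$K(R)\varepsilon$. If the constant in the smallness assumption is large
enough, then $\langle w\rangle=w$. Define $h[u]=(h_0,h_1)$ by
\[
\kappa_0\dot h_0=(\gamma_0w_t-w_x)(t,0),\qquad
\kappa_1\dot h_1=(\gamma_1w_t+w_x)(t,L).
\]
Then $u+z+w$ is the solution for $(U+\xi+\zeta,\omega+h[u])$. This proves
\eqref{sync} and the first bound in \eqref{hbounds}.

If we replace $u$ by $\tilde u$ and keep $w$ fixed, the nonlinear term in
\eqref{diff} changes by at most
$CR^{p-2}|z+w|\,|u-\tilde u|\leq K(R)\varepsilon\|u-\tilde u\|_\infty$.
The same holds for $w^1$ and $w^2$. We apply the above estimates to the
differences in the three problems and obtain the second bound. $\Box$

\medskip
The correction $h[u]$ depends on the future of the noise, so Girsanov's
theorem does not apply. We use instead a quantitative form of the
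Gaussian change of variables that goes back to Ramer \cite{Ra}.

\begin{lemma}\label{shift}
Let $h:\cW\to H$ satisfy $\|h(\omega)\|_H\leq\eta$ and
$\|h(\omega)-h(\tilde\omega)\|_H\leq\eta\|\omega-\tilde\omega\|$. Then the
total variation distance between the laws of $W$ and $W+h(W)$ is at most
$C\eta$.
\end{lemma}

\textbf{Proof:}
We may assume that $\eta$ is small. Let $I_n$ be the piecewise linear
interpolation on the $n$-th dyadic grid. It is an orthogonal projection
in $H$. On $\cW$ the operators $I_n$ are uniformly bounded and converge
strongly to the identity. The vector $G=I_nW$ is standard Gaussian in
$I_nH$ and independent of $W-G$.

The map $h_n=I_nh$ on $I_nH$ has Lipschitz constant at most $1/2$. Let
$A$ be its derivative, which exists almost everywhere. Since
$\|Ag\|_H\leq\eta\|g\|$ for all $g\in I_nH$, averaging over a standard
Gaussian $g$ shows that the Hilbert--Schmidt norm of $A$ is at most
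$C\eta$. By the transformation formula and Gaussian integration by parts,
the relative entropy of the law of $G+h_n(G)$ with respect to that of $G$
equals
\[
\Ex\Big[\tfrac12\|h_n(G)\|_H^2+\operatorname{tr}A-\log\det(1+A)\Big]
\leq\tfrac12\eta^2+\Ex\|A\|_{HS}^2\leq C\eta^2 .
\]
Pinsker's inequality gives the assertion for $W+h_n(I_nW)$. This
converges almost surely to $W+h(W)$, and the total variation distance is
lower semicontinuous under weak convergence. $\Box$

\begin{theorem}\label{coupling}
For each $b>0$ there is a constant $C_b$ with the following property. For
all $U,\tilde U\in X$ there are Brownian motions $W$, $\tilde W$ on a
common probability space such that
\[
\Prob\Big(\Phi(\tilde U,\tilde W)-\Phi(U,W)\neq\varrho\,\Pi(\tilde U-U)\Big)
\leq C_b\,\ee^{b\cV(U)}\|\tilde U-U\|^{1/2}.
\]
\end{theorem}

\textbf{Proof:}
We may assume that $\varepsilon=\|\tilde U-U\|\in(0,1]$. Let
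$\xi=\ell(\tilde U-U)$, $\zeta=\Pi(\tilde U-U)$ and
$n=1+4\log(1/\varepsilon)$. The set $\mathcal G=\{\cN\leq n\}$ is closed,
convex and symmetric. It contains the unit ball of $\cW$ and lies in a
ball of radius $C\sqrt n$. So the radial retraction $\psi$ of $\cW$ onto
$\mathcal G$ has Lipschitz constant at most $C\sqrt n$. By
\eqref{borell}, $\Prob(W\notin\mathcal G)\leq C\varepsilon$.

Let $u^\omega$ be the solution for $(U,\psi(\omega))$. By \eqref{lyap2}
it is bounded by a number $R$ with $R^{(p+3)/2}=C(\cV(U)+n)$. With a large
constant $C$ define
\[
\eta=\varepsilon\sqrt n\,\exp\big(C(\cV(U)+n)^{(p-1)/(p+3)}\big).
\]
Since $(p-1)/(p+3)<1$, we have
$\eta\leq C_b\,\varepsilon\,\ee^{b\cV(U)+n/8}
\leq C_b\,\ee^{b\cV(U)}\varepsilon^{1/2}$. So there is nothing to prove if
$\eta\geq1$. Otherwise Theorem \ref{steering} applies. By
\eqref{hbounds} and \eqref{lipschitz}, the map $h(\omega)=h[u^\omega]$
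satisfies the assumptions of Lemma \ref{shift}. Hence there is a Brownian
motion $\tilde W$ with $\Prob(\tilde W\neq W+h(W))\leq C\eta$. If
$W\in\mathcal G$ and $\tilde W=W+h(W)$, then \eqref{sync} and \eqref{ST}
give $\Phi(\tilde U,\tilde W)-\Phi(U,W)=\varrho\zeta$. $\Box$

\medskip
It remains to bring distant states close to each other. Fix a real zero
of $f$ and let $U_*$ be the corresponding constant state.

\begin{lemma}\label{reach}
Let $\mathcal B\subset X$ be bounded and let $\mathcal U$ be an open ball
with center $U_*$. Then there is an integer $k\geq1$ with
$\inf_{U\in\mathcal B}P^k(U,\mathcal U)>0$.
\end{lemma}

\textbf{Proof:}
{\bf Step 1 (States of finite energy).}
For $\xi,\xi'\in\cE$ we write $\xi\to\xi'$ if a finite energy solution of
the wave equation in {\bf (S)} leads from $\xi$ to $\xi'$. No boundary
condition is imposed, since the bath conditions can be read as the
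definition of an input of class $H^1$. The relation is transitive. With
$(u,u_t)^\dagger=(u,-u_t)$, time reversal shows that $\xi\to\xi'$ implies
$\xi'^\dagger\to\xi^\dagger$. We call $e=(\varphi,0)$ a steady state if
$\varphi''=f(\varphi)$ on $[0,L]$. The set $A_e=\{\xi:\xi\to e\}$
contains $e$. It is open in $\cE$: we can prolong a trajectory by resting
at $e$ and apply Theorem \ref{steering} with $\zeta=0$.

The sets $A_e$ cover $\cE$. To see this, consider the solution for
$(\xi,0)$. By the energy identity, $u$ is bounded and
$\int_0^\infty(u_t^2+u_x^2)(t,0)\,dt<\infty$. Choose $t_n\to\infty$ such
that $u(t_n,0)$ tends to a limit $a$. Then $(u,u_x)(t_n+\cdot,0)$ tends
to $(a,0)$ in $H^1\times L^2$ on $(-2L,2L)$. Modify $f$ outside the
closure of the range of $u$ so that it is globally Lipschitz. The
sidewise problem depends continuously on its data, as in the proof of
Theorem \ref{steering}, and its solution for the data $(a,0)$ does not
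depend on $t$. So $U(t_n)$ tends in $\cE$ to a steady state $e$. Since
$A_e$ is open, we have $\xi\in A_e$.

Now let $\xi\in A_e\cap A_{e'}$, and choose $e''$ with
$\xi^\dagger\to e''$. Then $e''\to\xi$, so that $e''\to e$ and
$e''\to e'$. Time reversal gives $e\to e''$ and $e'\to e''$. Hence
$A_e=A_{e'}$. So the open sets $A_e$ form a partition of the connected
space $\cE$. Thus $\xi\to U_*$ for all $\xi\in\cE$.

{\bf Step 2 (Bounded sets in $X$).}
We may assume that $\mathcal U$ is small. By Theorem \ref{steering}, each
$U\in\mathcal U$ can then be steered to $U_*+\varrho\Pi(U-U_*)\in\mathcal U$
in the time $T$. Let $O_j$ be the set of states that some input steers
into $\mathcal U$ at the time $jT$. These sets are open in $X$ and
increase with $j$. By Step 1 their union contains $\cE$. The function
$P^j(\cdot,\mathcal U)$ is lower semicontinuous. It is positive on $O_j$,
since the Wiener measure has full support.

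For $U\in\mathcal B$ and zero input, Theorem \ref{lyapunov} bounds $u$ and
$U(t)$ uniformly in time. By \eqref{ST} and \eqref{duhamel}, the states
$U(iT)-\varrho^i\Pi U$, $i\geq0$, stay in a fixed closed ball
$\mathcal K$ of $\cE$. This ball is compact in $X$. So there is $j$ such
that $P^j(\cdot,\mathcal U)$ has a positive lower bound at all points
within some distance $2\varepsilon$ of $\mathcal K$. Choose $i$ with
$\varrho^i\|U\|\leq\varepsilon$ on $\mathcal B$. By \eqref{lipschitz},
all sufficiently small inputs on $[0,iT]$ bring all of $\mathcal B$
within the distance $2\varepsilon$ of $\mathcal K$. These inputs have
positive probability. So $k=i+j$ has the required property. $\Box$

\section{Exponential convergence to the stationary state}
\label{sec:main}

For a function $d\geq0$ on $X\times X$ and probability measures
$\nu,\tilde\nu$ on $X$, let $\mathsf W_d(\nu,\tilde\nu)$ be the infimum
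of $\Ex\,d(U,\tilde U)$ over all couplings of $\nu$ and $\tilde\nu$. For
$d=\min\{1,\|U-\tilde U\|\}$ we write $\mathsf W$. This is a complete
metric for the weak convergence of probability measures on $X$.

\begin{theorem}\label{main}
Let $L,\gamma_0,\gamma_1,\Theta_0,\Theta_1>0$. Let $F$ be a polynomial of
even degree at least four with positive leading coefficient, and let
$\alpha$ satisfy \eqref{alpha}. Then system {\bf (S)} with $\omega=W$ has
exactly one invariant probability measure $\pi$ on $X$. It has the
following properties.
\begin{enumerate}
\item[(i)] There are $\theta,c,C>0$ such that
$\int\ee^{\theta\cV}d\pi<\infty$ and, for all $U\in X$ and $t\geq0$,
\begin{equation}\label{mixing}
\mathsf W\big(P_t(U,\cdot),\pi\big)\leq C\,(1+\cV(U))\,\ee^{-ct}.
\end{equation}
\item[(ii)] If $\gamma_0=1$ or $\gamma_1=1$, then \eqref{mixing} also
holds for the total variation distance. Otherwise $P_t(U,\cdot)$ and
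$\pi$ are mutually singular for all $U\in\cE$ and all $t\geq0$.
\item[(iii)] For $\pi$-almost every state, the quadratic variation of
$\rho_\pm$ along the dyadic partitions of $[0,L]$ equals $2L\Theta_\pm$,
where
\begin{align*}
\Theta_+&=\frac{(1-\mu_0^2)\Theta_0+\mu_0^2(1-\mu_1^2)\Theta_1}{1-\mu_0^2\mu_1^2},\\
\Theta_-&=\frac{(1-\mu_1^2)\Theta_1+\mu_1^2(1-\mu_0^2)\Theta_0}{1-\mu_0^2\mu_1^2}.
\end{align*}
\end{enumerate}
\end{theorem}

\begin{remark}
The numbers $\Theta_+$ and $\Theta_-$ are the temperatures of the short
waves that travel to the right and to the left. Their difference is a
positive multiple of $\Theta_0-\Theta_1$. In a Gibbs state the two
quadratic variations agree. So for $\Theta_0\neq\Theta_1$ the measure
$\pi$ is singular with respect to every Gibbs measure and with respect to
its own time reversal.
\end{remark}

\begin{remark}
The case $\gamma_0=\gamma_1=1$ describes a purely Hamiltonian system.
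Consider $u_{tt}-u_{xx}+1_{[0,L]}f(u)=0$ on the real line. Let $u_t$ and
$u_x$ initially be independent white noises of intensity $\Theta_0$ for
$x<0$ and $\Theta_1$ for $x>L$. Then the waves that enter $[0,L]$ satisfy
\eqref{node} with $\mu_0=\mu_1=0$. Hence the law of the state on $[0,L]$
tends to $\pi$ exponentially fast in total variation.
\end{remark}

{\bf Proof of Theorem \ref{main}.}
{\bf Step 1 (Exponential moments).}
We write $U_n=U(nT)$. Let $0<\vartheta\leq1/(4C_1)$. We iterate
\eqref{lyap1} and use the independence of the increments of $W$, Jensen's
inequality and \eqref{borell}. This gives
\begin{equation}\label{moments}
\Ex\,\ee^{\vartheta\cV(U_n)}\leq
\big(\Ex\,\ee^{(1+\cN(W))/4}\big)^{1/(1-\lambda)}\,\ee^{\vartheta\lambda^n\cV(U)}.
\end{equation}
Let $\theta=1/(4C_1^2)$ and $V=\ee^{\theta\cV}$. By \eqref{moments} there
is a constant $B$ such that $\Ex V(U_n)\leq V(U)/8+B$ for all $n\geq1$.
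By \eqref{lyap2} and \eqref{moments} we also have
\begin{equation}\label{between}
\Ex\,V(U(nT+s))\leq C\,\ee^{\lambda^n\cV(U)}\qquad\mbox{for }0\leq s\leq T.
\end{equation}

{\bf Step 2 (Contraction for nearby states).}
Choose $b>0$ so small that
$\lambda_1=\sqrt\varrho\;\Ex\,\ee^{bC_1(1+\cN(W))}<1$. Choose $\Gamma\geq1$
with $\lambda_1+C_b/\Gamma<1$ and define
\[
d(U,\tilde U)=\min\Big\{1,\ \Gamma\,\|U-\tilde U\|^{1/2}\,
\ee^{b\min\{\cV(U),\cV(\tilde U)\}}\Big\}.
\]
Note that $\mathsf W\leq\mathsf W_d$. Let $d(U,\tilde U)<1$ and, say,
$\cV(U)\leq\cV(\tilde U)$. For the coupling of Theorem \ref{coupling},
\eqref{lyap1} yields
\begin{align*}
\Ex\,d(U_1,\tilde U_1)&\leq\big(C_b\,\ee^{b\cV(U)}
+\Gamma\sqrt\varrho\;\Ex\,\ee^{b\cV(U_1)}\big)\|U-\tilde U\|^{1/2}\\
&\leq(\lambda_1+C_b/\Gamma)\,d(U,\tilde U).
\end{align*}
In particular, $P$ does not increase $\mathsf W_d$. Here and below we use
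that for a continuous cost optimal couplings exist and can be chosen
measurably, see \cite[Corollary 5.22]{Vi}.

Now take $k$ from Lemma \ref{reach} for $\mathcal B=\{V\leq8B\}$ and a
ball $\mathcal U$ with $d\leq1/2$ on $\mathcal U\times\mathcal U$. For
$U,\tilde U\in\mathcal B$ with $d(U,\tilde U)=1$ we use independent
noises. It follows that there is $\lambda_2<1$ such that
\begin{equation}\label{small}
\mathsf W_d\big(P^k(U,\cdot),P^k(\tilde U,\cdot)\big)\leq\lambda_2\,d(U,\tilde U)
\end{equation}
whenever $d(U,\tilde U)<1$ or $V(U)+V(\tilde U)\leq8B$.

{\bf Step 3 (Contraction for all states).}
As in \cite{HMS}, choose $a>0$ with $\lambda_2(1+2aB)<1$ and define
\[
\tilde d(U,\tilde U)^2=d(U,\tilde U)\,(1+a\Sigma),\qquad\Sigma=V(U)+V(\tilde U).
\]
For a coupling that is optimal for $d$, the Cauchy--Schwarz inequality
gives
\[
\big(\Ex\,\tilde d(U_k,\tilde U_k)\big)^2\leq
\Ex\,d(U_k,\tilde U_k)\;(1+a\Sigma/8+2aB).
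\]
If \eqref{small} applies, the right-hand side is at most
$\lambda_2(1+2aB)\,\tilde d(U,\tilde U)^2$. Otherwise $d(U,\tilde U)=1$
and $\Sigma>8B$, and it is at most
$1+3a\Sigma/8\leq\frac{1+3aB}{1+8aB}\,\tilde d(U,\tilde U)^2$. So $P^k$
contracts $\mathsf W_{\tilde d}$ by a factor $\lambda_3<1$. Moreover, we
have $\mathsf W_d\leq\mathsf W_{\tilde d}$.

Hence $(P^{jk}(U,\cdot))_j$ is a Cauchy sequence for $\mathsf W$, and its
limit $\pi$ does not depend on $U$. By the Feller property $\pi$ is
invariant for $P^k$. By dominated convergence it is the only such
measure. Since $\pi P_t$ is also invariant for $P^k$, we have
$\pi P_t=\pi$ for all $t$. Step 1 gives $\int V\,d\pi<\infty$.

Given $t$, let $j=\lfloor t/(2kT)\rfloor$ and write $t=nT+s+jkT$ with
$0\leq s<T$. If $\lambda^n\cV(U)\leq1$, then \eqref{between} bounds
$\mathsf W_{\tilde d}(P_{nT+s}(U,\cdot),\pi)$ by a constant. So
$\mathsf W_d(P_t(U,\cdot),\pi)\leq C\lambda_3^j$. Otherwise
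$\mathsf W_d(P_t(U,\cdot),\pi)\leq1\leq\lambda^n\cV(U)$. Since
$nT\geq t/2-T$, this proves \eqref{mixing}, even with $\mathsf W_d$ in
place of $\mathsf W$.

{\bf Step 4 (Proof of (iii)).}
By \eqref{ST} we have $\Pi U_{n+1}=\varrho\,\Pi U_n+G_n+Z_n$. Here $G_n$
is the linear response to the noise on $[nT,(n+1)T]$, and $Z_n$ is the
contribution of $f(u)$. Consider the stationary process indexed by all
integers. Then $\Pi U_0=\sum_{n\geq1}\varrho^{n-1}(G_{-n}+Z_{-n})$. By
\eqref{duhamel}, \eqref{lyap2} and (i), the maximum norms of the Riemann
invariants of $Z_n$ have a finite expectation that does not depend on
$n$. So the $Z_n$ add Lipschitz functions to $\rho_\pm$, which do not
change the quadratic variation. By \eqref{node}, the $G_n$ contribute
\[
\sum_{j\geq0}(\mu_0\mu_1)^j\Big(\sigma_0\dot W_0(-x-2jL)
+\mu_0\sigma_1\dot W_1(-x-L-2jL)\Big)
\]
to $R_+(0,x)$. For $x\in(0,L)$ the terms are independent white noises.
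The intensity of their sum is
$(\sigma_0^2+\mu_0^2\sigma_1^2)/(1-\mu_0^2\mu_1^2)=2\Theta_+$. The
computation for $R_-$ is symmetric.

{\bf Step 5 (Proof of (ii)).}
If $\gamma_0=1$ or $\gamma_1=1$, then $\varrho=0$. By Theorem
\ref{coupling}, the total variation distance between $P(U,\cdot)$ and
$P(\tilde U,\cdot)$ is at most $d(U,\tilde U)$. So the distance between
$P_{t+T}(U,\cdot)$ and $\pi$ is at most $\mathsf W_d(P_t(U,\cdot),\pi)$,
and Step 3 applies.

Now let $\mu_0\mu_1\neq0$ and $U\in\cE$. The initial state and $f(u)$ add
a function of class $H^1$ to $\rho_+$ at time $t$. The noise contributes
only finitely many terms of the series in Step 4. So the quadratic
variation of $\rho_+$ is almost surely smaller than $2L\Theta_+$. By
(iii) the two measures are mutually singular. $\Box$

\section{Conclusion}

We have shown that a semilinear string with a polynomial potential
between two Langevin baths has a unique stationary state, and that this
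state is approached at an exponential rate. The baths act as dissipative
node conditions, and sidewise estimates carry their effect into the
interior of the string. Our constants depend on the length of the string,
so the result makes no statement about Fourier's law. The stationary
state for the reservoirs of \cite{RT05} and for long discrete chains with
strong pinning is also not covered.

\end{document}
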